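# Global Solutions to the Einstein–Euler Equations and Their Decay to the Friedmann Universe

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the flat Friedmann universe is a global attractor for the plane-symmetric Einstein–Euler equations on the three-torus, with no cosmological constant and equation of state $p=a^2\rho$, for every $0<a<1$. Expanding initial data of arbitrarily large total variation launch a global entropy solution. Its variation decays like the reciprocal of conformal time, and its metric converges to a Friedmann metric. We also prove that every inhomogeneous classical solution breaks down in finite time, so this convergence always involves shock waves. The analysis combines a Nishida-type interaction estimate with a Lyapunov function built from the entropy and with an exact law for the spreading of rarefaction waves.

## 1. Introduction

### 1.1. The Relativistic Euler Equations

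A perfect fluid with energy density $\rho$, pressure $p$ and four-velocity $u$ has stress-energy tensor $T^{\alpha\beta}=(\rho+p)u^\alpha u^\beta+pg^{\alpha\beta}$, and moves according to $\nabla_\alpha T^{\alpha\beta}=0$. We assume throughout that
$$p=a^2\rho,\qquad 0<a<1. \tag{1.1}$$
This is the law of an ultra-relativistic gas, and $a^2=1/3$ describes radiation.

Smooth flows develop shocks, and Glimm's theorem [9] continues them only when the total variation is small. For (1.1) in flat spacetime and one space dimension, Smoller and Temple [22] removed this restriction by showing that the system has the structure found by Nishida [17] for an isothermal gas. Wissman [25] extended their theorem to the $3\times3$ system that includes the particle number. That equation decouples and will not be needed here.

A principal reason for studying (1.1) is that it models the early universe, where the fluid also generates the geometry. Temple and Smoller [24] suggested that shock dissipation, as in the theory of Glimm and Lax [10], should drive solutions in this era toward simple patterns. We prove a theorem of this kind.

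### 1.2. The Einstein–Euler Equations

We consider plane-symmetric metrics on $[1,\infty)\times\mathbb T^3$,
$$g=-e^{2\mu}dt^2+e^{2\lambda}dx^2+t^2(dy^2+dz^2), \tag{1.2}$$
where all unknowns depend only on $t$ and $x\in\mathbb R/\mathbb Z$. The fluid moves in the $x$-direction with velocity $v=\tanh\theta$. Put
$$K=a^2,\qquad \gamma=1+K,\qquad \nu=\frac1\gamma\in\left(\tfrac12,1\right),\qquad c=\frac{1+3K}{2}\in\left(\tfrac12,2\right).$$
In the orthonormal frame of (1.2),
$$T^{00}=\rho(\cosh^2\theta+K\sinh^2\theta),\quad T^{01}=\gamma\rho\cosh\theta\sinh\theta,\quad T^{11}=\rho(\sinh^2\theta+K\cosh^2\theta).$$
The Einstein equations $G=8\pi T$, which contain the Euler equations, are (see [19])
$$e^{-2\mu}(2t\lambda_t+1)=8\pi t^2T^{00},\quad e^{-2\mu}(2t\mu_t-1)=8\pi t^2T^{11},\quad \mu_x=-4\pi te^{\lambda+\mu}T^{01}, \tag{1.3}$$
$$(e^{\mu-\lambda}\mu_x)_x-(e^{\lambda-\mu}\lambda_t)_t-t^{-1}(e^{\lambda-\mu})_t=8\pi e^{\lambda+\mu}p. \tag{1.4}$$
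The second law of thermodynamics, $\nabla_\alpha(\rho^\nu u^\alpha)\ge0$, reads
$$(t^2e^\lambda\rho^\nu\cosh\theta)_t+(t^2e^\mu\rho^\nu\sinh\theta)_x\ge0. \tag{1.5}$$
An *entropy solution* satisfies (1.3)–(1.5) in the sense of distributions. On bounded time intervals we require that $\ln\rho$, $\theta$, $\lambda$ be bounded and continuous in $t$ with values in $L^1$, and that $\mu$ be Lipschitz.

The flat Friedmann solutions are
$$g=-C_\infty^2t^{2c}dt^2+t^2(dx^2+dy^2+dz^2),\qquad \rho=\frac{3}{8\pi C_\infty^2t^{3\gamma}},\qquad v=0, \tag{1.6}$$
where $x$ may have any period. Here $t$ is the scale factor, and conformal time is proportional to $t^c$.

With a positive cosmological constant, Friedmann solutions are stable among smooth solutions when $K<1/3$ [21]. Without one, the expansion decelerates. Linear sound waves on (1.6) have amplitude $t^{(3K-1)/2}$, so they do not decay for radiation, and they grow when $K>1/3$. On fixed decelerating backgrounds, shock formation from small data is studied in [23, 8, 18]. For the coupled equations, breakdown is proved for certain data in [20] and is observed numerically for small data in [16].

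Solutions of the coupled equations with shocks were constructed locally in time by Groah and Temple [11] in spherical symmetry, and in [4] in plane symmetry. LeFloch and Rendall [15] and Grubic and LeFloch [12] obtained global foliations in Gowdy symmetry. Le Floch and LeFloch [14] treat finite-energy data with $\mathbb T^2$ symmetry. Thus global existence alone is not new. To our knowledge, the behavior of these solutions as $t\to\infty$ has not been determined, even for small data.

### 1.3. Statement of Main Theorems

**1. Theorem.** *Let $0<a<1$. Let $\rho_0>0$, $-1<v_0<1$, $\lambda_0$, $\mu_0$ be periodic data at $t=1$ that satisfy the last equation of (1.3), with*
$$\mathrm{Var}\{\ln\rho_0\}+\mathrm{Var}\Big\{\ln\frac{1+v_0}{1-v_0}\Big\}+\mathrm{Var}\{\lambda_0\}<\infty .$$
*Then there is an entropy solution, defined for all $t\ge1$, such that*
$$\mathrm{Var}\{\ln\rho(\cdot,t)\}+\mathrm{Var}\Big\{\ln\frac{1+v(\cdot,t)}{1-v(\cdot,t)}\Big\}+\sup_x|v(x,t)|\le Nt^{-c}. \tag{1.7}$$
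*Moreover, there are a constant $C_\infty>0$ and a bounded function $\lambda_\infty(x)$ such that, with $\omega=\min\{c,2-c\}$,*
$$\big|\mu-\ln(C_\infty t^c)\big|+\big|\lambda-\ln t-\lambda_\infty\big|+|t\mu_t-c|+|t\lambda_t-1|+\Big|\frac{8\pi}{3}C_\infty^2t^{3\gamma}\rho-1\Big|\le Nt^{-\omega} \tag{1.8}$$
*almost everywhere. The constant $N$ depends on $a$ and the data.*

In the coordinate $\int e^{\lambda_\infty}dx$, (1.8) says that the solution converges uniformly to (1.6). For radiation, $c=\omega=1$.

**2. Theorem.** *Suppose that the data are not homogeneous, that is, $v_0\not\equiv0$ or $\rho_0$ is not constant. Then the solution of Theorem 1 does not satisfy (1.5) with equality, and no locally Lipschitz solution with these data exists for all $t\ge1$.*

So in plane symmetry the Friedmann universe is unstable to every inhomogeneous perturbation in the class of smooth solutions, yet it attracts all data once shocks are admitted. We do not prove uniqueness of entropy solutions. Theorem 1 concerns the solution we construct, which agrees with the classical one as long as the latter exists. We also note that plane symmetry excludes gravitational waves.

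The functional of [22] does not increase at wave interactions, but the gravitational source terms can make it grow, so a decay mechanism is needed. The one we use goes back to Glimm and Lax [10]: a rarefaction wave must either spread or be cancelled. Their theory requires small oscillation. Asakura [3] proved decay for large data in the isothermal gas, where there are no sources and the variation is bounded in advance. Here there is no uniform a priori bound on the variation, the rescaled density or the Lorentz factor.

We proceed in three steps. First, a Lyapunov function shows that the torus becomes small compared with the Hubble radius, while its entropy stays comparable to the maximum allowed by its energy. Second, a functional of Bony's type [5] shows that every sound ray must cross a definite amount of entropy. This gives an upper bound on the density. Third, Lax's integrating factor [13] defines a width for waves that is exactly preserved across shocks of the other family, of any strength. The entropy crossed by a rarefaction wave then bounds its spreading from below, and the energy bounds the total width available.

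Section 2 reduces the equations and studies their elementary waves. Section 3 contains the approximation scheme and the decay estimate. The theorems are proved in Section 4, and the interaction estimates are verified in Section 5.

## 2. Relativistic Gas Dynamics

### 2.1. Gas Dynamics in an Expanding Spacetime

Define
$$\tau=\ln t,\qquad A=\frac{e^{\lambda-\mu}}{t},\qquad (w,E,J,P)=4\pi t^2e^{2\mu}\,(\rho,T^{00},T^{01},T^{11}).$$
Thus $E,J,P$ are the functions $T^{00},T^{01},T^{11}$ with $w$ in place of $\rho$. They satisfy
$$E-P=(1-K)w,\qquad P-Kw=E-w,\qquad |J|\le E,\qquad w\cosh^2\theta\le E.$$
The Friedmann solution has $w=3/2$. Equations (1.3) become
$$\lambda_\tau=E-\tfrac12,\qquad \mu_\tau=P+\tfrac12,\qquad \mu_x=-AJ, \tag{2.1}$$
and we obtain a closed system,
$$(AE)_\tau+J_x=-cAw,\qquad (AJ)_\tau+P_x=0,\qquad A_\tau=A\big((1-K)w-2\big). \tag{2.2}$$
The third equation comes from the first two of (2.1). The second is $\mu_{\tau x}=\mu_{x\tau}$, and the first is (1.4) after substitution. Since $\mu$ is periodic,
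$$\oint AJ\,dx=0. \tag{2.3}$$
Using (2.1) and $P\cosh\theta-J\sinh\theta=Kw\cosh\theta$, we find that (1.5) is equivalent to
$$(Aw^\nu\cosh\theta)_\tau+(w^\nu\sinh\theta)_x\ge Aw^\nu\cosh\theta\,\Big[(1-\nu)\big((1-K)w-2\big)-\nu c\Big]. \tag{2.4}$$

Conversely, suppose that $(w,\theta,A)$ satisfies (2.2) and (2.4), with data coming from Theorem 1. Then (2.3) is conserved, the last two equations of (2.1) define a periodic Lipschitz function $\mu$, and $\lambda=\mu+\tau+\ln A$ completes an entropy solution.

### 2.2. Entropy Estimates

Let
$$\ell=\oint A\,dx,\quad \mathcal E=\oint AE\,dx,\quad \mathcal D=\oint Aw\,dx,\quad \mathcal S=\oint Aw^\nu\cosh\theta\,dx,$$
$$d=\mathcal D/\mathcal E\in(0,1],\qquad R=\ell/\mathcal E,\qquad q=\mathcal S/(\mathcal E^\nu\ell^{1-\nu}).$$
The number $\ell$ is the length of the circle in Hubble units. Integrating (2.2) gives
$$\mathcal E'=-cd\,\mathcal E,\qquad \ell'=(1-K)\mathcal D-2\ell,\qquad R'=(1-K)d-(2-cd)R, \tag{2.5}$$
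and Hölder's inequality gives
$$q\le d^{\,\nu-1/2}\le1. \tag{2.6}$$

**2.1. Proposition.** *There are constants $B\ge1$ and $d_0>0$, depending only on $a$ and the data, such that every entropy solution satisfies*
$$\ell/B\le\mathcal E\le B\ell,\qquad \mathcal S\ge\ell/B,\qquad \ell\le Be^{-cd_0\tau}$$
*for as long as it exists.*

*Proof.* By (2.5), $\mathcal E\le\mathcal E(0)$ and $R\le R_1:=\max\{R(0),2/3\}$. The main point is to bound $q$ from below.

The function $\mathcal M=te^{-2\mu}$, which is twice the Hawking mass, satisfies $(\ln\mathcal M)_\tau=-2P$ and $(\ln\mathcal M)_x=2AJ$. So the oscillation of $\ln\mathcal M$ at each time is at most $\mathcal E(0)$. Put
$$\mathcal S_*=t^{7/2-3\nu}\oint\mathcal M^{\nu-1/2}Aw^\nu\cosh\theta\,dx,\qquad Y=\oint t^2\mathcal M^{(1-K)/(2K)}A\,dx .$$
Up to a constant factor, $\mathcal S_*$ is the total entropy in (1.5), so it is nondecreasing. The integrand of $Y$ has logarithmic derivative $-(1-K)(E-w)/K$. Hence
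$$\frac{Y'}{Y}\le-\frac{c_0}{K}\,\frac{1-d}{R},\qquad c_0=(1-K)e^{-(1-K)\mathcal E(0)/(2K)}.$$
Define $Z=\mathcal S_*Y^{-K\nu}(t^c\mathcal E)^{-\nu}$. The powers of $t$ and $\mathcal M$ cancel, because
$$\tfrac72-3\nu=2K\nu+c\nu,\qquad \nu-\tfrac12=\tfrac12(1-K)\nu,\qquad K\nu=1-\nu.$$
So $Z/q$ lies between two positive constants. Also
$$(\ln Z)'\ge\nu(1-d)\Big(\frac{c_0}{R}-c\Big). \tag{2.7}$$

Choose $d_1>0$ so small that $R'\le-R$ whenever $d\le d_1$ and $R\ge c_0/c$. By (2.6), we can choose $0<Z_1<Z(0)$ so that $Z\le Z_1$ implies $d\le d_1$. On a maximal interval where $Z<Z_1$, the ratio $R$ falls to $c_0/c$ or below within time $\tau_*=\max\{0,\ln(cR_1/c_0)\}$, and it stays there. By (2.7), $\ln Z$ decreases by at most $\nu c\tau_*$ before that time and does not decrease afterwards. Thus $Z\ge Z_1e^{-\nu c\tau_*}$ always.

It follows that $q$ is bounded below, and by (2.6) that $d\ge d_0>0$. Now (2.5) gives $\mathcal E\le\mathcal E(0)e^{-cd_0\tau}$ and $R'\ge(1-K)d_0-2R$, so $R$ is bounded below as well. These bounds imply the proposition. ∎

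### 2.3. Riemann Invariants and Jump Conditions

Freeze $A$ in time, drop the sources, and use the coordinate $\xi=\int A\,dx$. Then (2.2) becomes the flat system
$$E_\tau+J_\xi=0,\qquad J_\tau+P_\xi=0, \tag{2.8}$$
studied in [22, 25]. We describe a speed $\tanh\zeta$ by its rapidity $\zeta$. Put
$$b=\operatorname{artanh}a,\qquad k=\tanh2b=\frac{2a}{1+a^2},\qquad \varphi=\frac k2\ln w,\qquad U=(\varphi,\theta).$$
The characteristics of the first and second families have rapidities $\theta-b$ and $\theta+b$. The Riemann invariants are $r=\theta-\varphi$ and $s=\theta+\varphi$. Reflection in $x$ exchanges the two families, and exchanges $s$ with $-r$, so we usually argue for the second family only.

Consider a 2-shock of rapidity $\zeta$, with left and right states $U_l,U_r$, and let $\psi=\zeta-\theta$ on each side. In its rest frame, the jump conditions say that
$$w\sinh\psi\cosh\psi\quad\text{and}\quad w(\sinh^2\psi+K\cosh^2\psi)\quad\text{are continuous.} \tag{2.9}$$
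Hence $\tanh\psi_l\tanh\psi_r=K$. Admissible shocks have $0<\psi_l<b<\psi_r$, and they produce entropy [22, 25]. Eliminating $\psi$ gives
$$\sinh(\theta_l-\theta_r)=k\sinh\frac{\varphi_l-\varphi_r}{k}.$$

Define the *strength* of a 1-wave as $\alpha=\varphi_r-\varphi_l$, and that of a 2-wave as $\beta=\varphi_l-\varphi_r$. Shocks have positive strength and rarefactions have negative strength. Across a wave of strength $\sigma$ in either family, $\theta_l-\theta_r=h(\sigma)$, where
$$h(\sigma)=\sigma\quad(\sigma\le0),\qquad h(\sigma)=\operatorname{arsinh}\big(k\sinh(\sigma/k)\big)\quad(\sigma\ge0).$$
The function $h$ is convex, $h(\sigma)=\sigma+O(|\sigma|^3)$, and $1\le h'\le1/k$.

A *current* is a pair $X=(X^0,X^1)$ of functions of the state. Its flux from right to left across a curve of rapidity $\zeta$ is $f_X=X^0\tanh\zeta-X^1$. We will measure the widths of waves with the currents
$$\mathcal W_\pm=w^{1/2}\big(\cosh(\theta\pm b),\sinh(\theta\pm b)\big).$$

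**2.2. Lemma.** *The flux of $\mathcal W_-$ is continuous across every 2-shock. For a 2-wave of small strength $\beta\neq0$ of either sign, continuity of this flux determines a rapidity*
$$\zeta=\tfrac12(\theta_l+\theta_r)+b+O(\beta^2). \tag{2.10}$$
*If the wave is represented by a jump with this rapidity, then $\mathcal W_+$ flows from the jump into each of the two adjacent regions at the rate*
$$-\beta\,\big(\tfrac12+O(\beta)\big)\,\frac{w^{1/2}}{\cosh(\theta+b)}. \tag{2.11}$$
*The error terms depend only on $a$. The same statements hold for 1-waves, with $+$ and $-$ exchanged.*

*Proof.* The flux of $\mathcal W_\pm$ is $w^{1/2}\sinh(\psi\mp b)/\cosh\zeta$. The quantity
$$w\sinh^2(\psi+b)=\cosh^2b\,\big[w(\sinh^2\psi+K\cosh^2\psi)+2aw\sinh\psi\cosh\psi\big]$$
is continuous across a shock by (2.9). This proves the first statement.

For the second, put $z=\zeta-\frac12(\theta_l+\theta_r)+b$. Continuity of the flux means
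$$\frac{\sinh(z+h(\beta)/2)}{\sinh(z-h(\beta)/2)}=e^{\beta/k}.$$
Hence $\coth z=1/k+O(\beta^2)$, which is (2.10). Then $\psi_l-b=-\beta/2+O(\beta^2)$ and $\psi_r-b=\beta/2+O(\beta^2)$, which gives (2.11). ∎

### 2.4. The Riemann Problem and Interaction Estimates

The Riemann problem with states $U_l,U_r$ is solved by a 1-wave followed by a 2-wave, whose strengths satisfy
$$\varphi_r-\varphi_l=\alpha-\beta,\qquad \theta_l-\theta_r=h(\alpha)+h(\beta). \tag{2.12}$$
Since $1\le h'\le1/k$, this is a globally bi-Lipschitz correspondence between $U_r-U_l$ and $(\alpha,\beta)$. From left to right, $s$ changes by $\alpha-h(\alpha)\le0$ across the 1-wave and by $-\beta-h(\beta)$ across the 2-wave. Therefore:

**(M)** *From left to right, $s$ increases only across 2-rarefactions. No state in the solution of a Riemann problem has $s>\max\{s_l,s_r\}$.*

Let $\varepsilon=2k/(1+k)<1$. For a piecewise constant periodic $U$, define
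$$\Phi(U)=\sum\big(|\sigma|+\varepsilon\max\{\sigma,0\}\big),$$
where the sum is over all waves in the Riemann problems at the jumps of $U$. Then $\Phi$ is comparable to $\mathrm{Var}\{U\}$, with constants depending only on $a$. For $\varepsilon=0$ this is the functional of [22]. The extra weight on shocks follows Amadori and Corli [1].

**2.3. Proposition.** *Waves of different families cross without change of strength. When two waves of the same family interact, the total shock strength in that family does not increase, and $\Phi$ decreases by at least $\varepsilon$ times each of the following:*

1. *the absolute strength of the reflected wave;*
2. *the absolute strength lost by an incoming rarefaction, if there is one.*

The proof is in Section 5.

## 3. The Front Tracking Scheme

### 3.1. The Scheme

We work on an interval $[\tau_0,\tau_0+\Delta]$ with $\Delta\le1$. The data are a piecewise constant $U$ and a function $A$ with $\ln A$ bounded. Let $\delta$ be a small number that divides $\Delta$. We alternate two operations.

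*Transport.* Between the times $\tau_0+j\delta$ we freeze $A$ and solve (2.8) by front tracking [6]. Each jump is resolved by (2.12). A new rarefaction is divided into the least number of equal fronts of absolute strength at most $\delta$. A rarefaction front that continues an existing front of its family is never divided. Shocks move with their exact speed, and rarefaction fronts move with the rapidity given by Lemma 2.2. By (2.10), two rarefaction fronts of the same family never meet.

*Source step.* At the times $\tau_0+j\delta$, $j\ge1$, we advance the state at each fixed $x$ for time $\delta$ by the equations (2.2) without their $x$-derivatives. Explicitly, $A'=A((1-K)w-2)$ and
$$(\ln w)'=2-(1-K)w-c\,\frac{1+v^2}{1-Kv^2},\qquad \theta'=\frac{cv}{1-Kv^2}. \tag{3.1}$$
The function $U$ remains piecewise constant.

As usual [6], arbitrarily small changes of speed ensure that only two fronts meet at a time, and that none meet at a source step. We take these changes so small that their total effect on every balance below is $o(\delta^2)$, and we ignore them.

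The flow (3.1) has the following properties, with $C$ depending only on $a$:

- $s'\le C$ and $-r'\le C$.
- The quantities $A$, $AE$ and $Aw^\nu\cosh\theta$ have logarithmic derivatives at least $-C$. The quantities $AE$ and $A(E\pm J)$ do not increase.
- On the half-plane $w\le\bar w$, the vector field is Lipschitz in $U$ with constant $C(1+\bar w)$.

By the last property, a source step changes the strength $\sigma$ of a front by at most $C(1+\bar w)\delta|\sigma|$. It also creates a wave of the other family of at most that absolute strength.

**3.1. Proposition.** *Consider a family of data for which $\Phi(U)$, $\|U\|_\infty$ and $\|\ln A\|_\infty$ are uniformly bounded. For small $\delta$ the scheme is defined on $[\tau_0,\tau_0+\Delta]$, and these three quantities remain uniformly bounded. If $\delta\to0$ and the data converge in $L^1$, then a subsequence converges in $L^1$, at every time, to a solution of (2.2) and (2.4) that is Lipschitz in time with values in $L^1$.*

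*Proof.* In this proof $C_*$ may depend on the given bounds. By (M) and (3.1), the suprema of $s$ and $-r$ increase by at most $C\Delta$. So $w$ and $|\ln A|$ stay bounded. By Proposition 2.3, $\Phi$ increases only at source steps, and there by a factor of at most $1+C_*\delta$. Hence $\Phi\le C_*$, and rarefaction fronts have absolute strength at most $C_*\delta$. Fronts have bounded speed, so
$$\|U(\tau)-U(\tau')\|_{L^1}\le C_*(|\tau-\tau'|+\delta).$$
Together with the variation bound, this bounds $\|U\|_\infty$.

On each front, the defect in the jump conditions for energy and momentum is zero for a shock, and at most $C_*\delta|\sigma|$ for a rarefaction. The same bound holds for the entropy defect on rarefactions. The total defect is therefore at most $C_*\delta$ per unit time.

We next show that collisions cannot accumulate between two source steps, by an argument similar to one in [2]. The number of fronts increases only when a reflected rarefaction is divided, and each such event lowers $\Phi$ by at least $\varepsilon\delta$. So the number of fronts is constant shortly before a first accumulation time. Take a maximal block of consecutive fronts in which each neighboring pair collides infinitely often. The block shrinks to a point.

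After every collision, the left outgoing front is a 1-front and the right one is a 2-front. Eventually, then, the block is bounded by a 1-front on the left and a 2-front on the right. Fluid enters through both. The entropy $\int Aw^\nu\cosh\theta\,dx$ in the block thus grows at a rate of at least $1/C_*-C_*\delta>0$. This is impossible, since it tends to zero.

Helly's theorem now gives a convergent subsequence of $U$. The functions $\ln A$ converge too, since they are Riemann sums of $(1-K)w-2$ up to $O(\delta)$. The defects vanish in the limit, shocks produce entropy, and the source steps converge to the right sides of (2.2) and (2.4). ∎

### 3.2. Estimates on Approximate Solutions

Write $\ell_0=\ell(\tau_0)$. We now assume that
$$\mathcal E(\tau_0)\le B\ell_0,\qquad \mathcal S(\tau_0)\ge\ell_0/B,\qquad n_0\ell_0\le\Delta\le\Delta_0, \tag{H}$$
where $n_0\ge1$ is large and $\Delta_0\le1$ is small, depending only on $a$ and $B$. In this section, **$C$ depends only on $a$ and $B$**. In particular, it does not depend on $\Delta$ or on the variation of the data. We keep the data fixed, take $\delta$ small, and write $o(1)$ for terms that vanish as $\delta\to0$.

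The properties of (3.1), the defect bound and (2.6) give, throughout the interval,
$$\ell_0/C\le\ell\le C\ell_0,\qquad \mathcal E\le C\ell_0,\qquad \ell_0/C\le\mathcal S\le C\ell_0. \tag{3.2}$$
The total loss of the density $Aw^\nu\cosh\theta$ over the interval is at most $C\Delta\ell_0+o(1)$. By (3.2), its total gain, at shocks and source steps together, is therefore at most $C\ell_0$.

A *2-curve* is a continuous curve $x=\chi(\tau)$ that spans the interval and consists of finitely many pieces. Each piece is either a 2-characteristic of a constant state or part of a 2-rarefaction front. We evaluate the solution on the right side of the curve. Along a 2-curve, $\psi=\zeta-\theta=b+o(1)$.

**3.2. Proposition.** *Along every 2-curve,*
$$\int w\,d\tau\le C\Delta,\qquad \int\frac{w^\nu}{\cosh\theta}\,d\tau\ge\frac{\Delta}{C}. \tag{3.3}$$

*Proof.* For two currents $X,\tilde X$ with nonnegative densities, put $|X|=\oint AX^0dx$ and
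$$Q(\tau)=\iint_{\chi<x<x'<\chi+1}(AX^0)(x)\,(A\tilde X^0)(x')\,dx\,dx' .$$
If both currents are conserved, then between source steps
$$Q'=|X|f_{\tilde X}-|\tilde X|f_X-\oint(X^1\tilde X^0-X^0\tilde X^1)A\,dx, \tag{3.4}$$
where the fluxes are taken across $\chi$. The defects at rarefaction fronts contribute $o(1)$ to the integral of this identity. In both applications below, $0\le Q\le C\ell_0^2$.

First take $X=(1,0)$ and $\tilde X=(E,J)$. Then (3.4) gives $\ell f_{\tilde X}\le Q'+2\mathcal E$. A source step lowers $Q$ by at most $C\delta\ell_0^2$. The fluxes of the currents $(E\pm J,J\pm P)$ are
$$\frac{we^{\pm\theta}(\sinh\psi\mp K\cosh\psi)}{\cosh\zeta}. \tag{3.5}$$
Both are positive, since $\tanh b=a>K$. Their average is $f_{\tilde X}$, which is therefore comparable to $w$. Integrating in time gives $\int w\,d\tau\le C(\ell_0+\Delta)\le C\Delta$.

Next take $X=(E+J,J+P)$ and $\tilde X=w^\nu(\cosh\theta,\sinh\theta)$. Then $f_X\ge0$ by (3.5), $f_{\tilde X}$ is comparable to $w^\nu/\cosh\theta$, and
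$$X^1\tilde X^0-X^0\tilde X^1=Kw^{1+\nu}e^\theta .$$
The density $AX^0$ does not increase at source steps, and the total gain of $A\tilde X^0$ is at most $C\ell_0$. So shocks and source steps add at most $C\ell_0^2$ to $Q$, and (3.4) yields
$$C\ell_0\int\frac{w^\nu}{\cosh\theta}\,d\tau\ \ge\ K\int\!\!\oint w^{1+\nu}e^\theta A\,dx\,d\tau-C\ell_0^2 . \tag{3.6}$$

We have $w^\nu\cosh\theta\le E^{1/2}w^{\nu-1/2}\le E^\nu$, with $1/2<\nu<1$. Hence the ratio $w^\nu\cosh\theta/(1+E)$ tends to zero as $U$ leaves every compact set. For each $\eta>0$ there is thus a constant $C_\eta$ with
$$w^\nu\cosh\theta\le\eta(1+E)+C_\eta w^{1+\nu}e^\theta .$$
Integrate this against $A\,dx$, use (3.2), and take $\eta$ small. We get $\oint w^{1+\nu}e^\theta A\,dx\ge\ell_0/C$ at every time. With (3.6), this proves the second inequality when $n_0$ is large. ∎

**3.3. Proposition.** *There is a constant $S_0$, depending only on $a$ and $B$, such that $s\le S_0$ and $-r\le S_0$ at time $\tau_0+\Delta$.*

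*Proof.* Starting from any point at the final time, we draw a 2-curve backward. At the point reached so far, let $U_0,\dots,U_m$ be the states that border it from below, numbered from left to right. Among those with the largest $s$, let $U_i$ be the leftmost.

If $i\ge1$, then by (M) the front on the left of $U_i$ is a 2-rarefaction, and we follow it backward. If $i=0$, then the front on the right of $U_0$, if there is one, is not a 2-rarefaction. It is therefore slower than the 2-characteristics of $U_0$, and we can follow such a characteristic backward inside $U_0$.

We repeat the choice at the next front, collision or source step that we reach. This happens finitely many times. By (M) and (3.1), $s$ does not decrease as we move backward, except by at most $C\delta$ at each source step.

By (3.3), there is a point on this curve where $w^\nu/\cosh\theta\ge(1+w)/C$. Since $0<\nu<1$, this inequality gives $|U|\le C$ at that point. So $s\le C+C\Delta$ at the starting point. The bound for $-r$ follows by reflection. ∎

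We come to the main estimate.

**3.4. Proposition.** *Assume in addition that $s\le S_0$ and $-r\le S_0$ at time $\tau_0$, and write $\Phi_0=\Phi(\tau_0)$. Then $\Phi\le2\Phi_0$ throughout the interval, and*
$$\Phi(\tau_0+\Delta)\le(1-c_1)\Phi_0+C\,\frac{\ell_0}{\Delta}+o(1), \tag{3.7}$$
*where $c_1\in(0,1)$ depends only on $a$ and $B$.*

*Proof.* Throughout the interval, $w^{k/2}e^{|\theta|}\le C$. Since $k<1$, this gives
$$w\le C,\qquad w^{1/2}\cosh\theta\le C. \tag{3.8}$$
So each source step changes strengths by a factor $1+O(\delta)$, with constants of type $C$. Take $\Delta_0$ so small that the product of all these factors lies in $[1/2,2]$ and that $\Phi\le2\Phi_0$. The waves created at source steps have total absolute strength at most $C\Delta\Phi_0$. If $\mathcal I$ denotes the total decrease of $\Phi$ at collisions, then
$$\Phi(\tau_0+\Delta)\le\Phi_0+C\Delta\Phi_0-\mathcal I. \tag{3.9}$$
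We will bound $\mathcal I$ from below.

*Pairs of fronts.* Since $\theta$ is periodic, $\sum h(\sigma)=0$. So the total absolute strength of the rarefactions is at least that of the shocks, and hence is at least $\Phi_0/3$ at time $\tau_0$. For small $\delta$, each initial fan consists of fronts of absolute strength between $\delta/2$ and $\delta$. Group these into disjoint pairs of neighbors, leaving out at most one front in each fan. The number of pairs is at least $(\Phi_0/6-o(1))/\delta$.

Follow the two fronts of a pair forward in time. Define the *charge* of the pair as the sum of two quantities:

- the absolute strength that its two fronts have lost in collisions with shocks;
- the strength of the shocks of its own family that have been created between its fronts, by reflection or at source steps.

Fix a small $\eta<1/8$, to be chosen below in terms of $a$ and $B$. When the charge reaches $\eta\delta$, we call the pair *spent* and stop following it.

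Until then, both fronts are rarefactions of absolute strength between $\delta/8$ and $2\delta$. No shock of their family can pass through either of them. By Proposition 2.3, the shocks of that family lying between them have total strength at most $2\eta\delta$.

*Spent pairs.* The strips between the fronts of different pairs of one family are disjoint. So each lost or created wave is charged at most once. By Proposition 2.3, the total charge is at most $2\mathcal I/\varepsilon+C\Delta\Phi_0$. The number of spent pairs is thus at most
$$\frac{C(\mathcal I+\Delta\Phi_0)}{\eta\delta}. \tag{3.10}$$

*Surviving pairs.* Consider a pair of 2-fronts $\chi_1<\chi_2$ that is never spent, and define its width
$$W(\tau)=\int_{\chi_1}^{\chi_2}w^{1/2}\cosh(\theta+b)\,A\,dx .$$
By Lemma 2.2, the 1-fronts in the strip make no contribution to $W'$, whatever their strength. By (2.11), the 2-rarefactions contribute positively, including the two boundary fronts. By (2.11) and (3.8), the 2-shocks contribute at least $-C\eta\delta$. Keeping only the contribution of $\chi_1$ among the positive terms, we get
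$$W'\ge\frac{\delta}{C}\,\frac{w^{1/2}}{\cosh\theta}\bigg|_{\chi_1}-C\eta\delta$$
between source steps. A source step multiplies $W$ by at least $1-C\delta$.

Now $\chi_1$ is a 2-curve, and $w^\nu\le Cw^{1/2}$ by (3.8). Proposition 3.2 therefore gives
$$W(\tau_0+\Delta)\ge\delta\Delta\,(1/C-C\eta),$$
with constants independent of $\eta$. Fix $\eta$ so that the bracket is at least $1/(2C)$. The strips are disjoint, so by (3.2) and (3.8) their widths add up to at most $C\ell_0$. The same holds for pairs of 1-fronts. The number of surviving pairs is thus at most
$$\frac{C\ell_0}{\delta\Delta}. \tag{3.11}$$

Adding (3.10) and (3.11) and multiplying by $\delta$, we find
$$\Phi_0\le C\mathcal I+C\Delta\Phi_0+C\ell_0/\Delta+o(1).$$
Insert this lower bound for $\mathcal I$ into (3.9). For $\Delta_0$ small we obtain (3.7). ∎

## 4. Existence and Decay

### 4.1. Proof of Theorem 1

Let $B$ be the constant of Proposition 2.1, which is determined by the data. We apply Section 3.2 with $2B$ in place of $B$. Fix $\Delta\le\Delta_0$ so small that
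$$(1-c_1)e^{2\Delta}<1, \tag{4.1}$$
and put $\tau_j=j\Delta$.

*Construction.* Suppose that an entropy solution has been built on $[0,\tau_j]$. Suppose also that we have uniformly bounded, piecewise constant functions $U_j^n\to U(\tau_j)$ in $L^1$, with
$$\Phi_j:=\limsup_n\Phi(U_j^n)<\infty.$$
For $j=0$ these exist because the data have finite variation.

Run the scheme from $(U_j^n,A(\tau_j))$, with $\delta=\delta_n\to0$ so small that the estimates of Section 3 apply, whenever their hypotheses hold, with all terms $o(1)$ below $1/n$. By Proposition 3.1, a subsequence converges to a continuation of the solution to $[\tau_j,\tau_{j+1}]$. The final states of the approximations provide $U_{j+1}^n$. By induction we obtain a global entropy solution.

*Decay of the variation.* From here on, constants may depend on the data. By Proposition 2.1, there is a $j_0$ such that (H) holds on the $j$-th interval for all $j\ge j_0$ and all large $n$. By Proposition 3.3, the extra hypothesis of Proposition 3.4 then holds for $j>j_0$. Hence
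$$\Phi_{j+1}\le(1-c_1)\Phi_j+C\ell(\tau_j),\qquad j>j_0 .$$
By (2.5), $\ell(\tau)\ge e^{-2\Delta}\ell(\tau_j)$ on $[\tau_j,\tau_{j+1}]$. So (4.1) shows that $\Phi_j/\ell(\tau_j)$ is bounded. Since the variation is lower semicontinuous,
$$\mathrm{Var}\{U(\cdot,\tau)\}\le C\ell(\tau),\qquad \tau\ge0. \tag{4.2}$$

*Convergence to the Friedmann solution.* By (2.3), $\theta$ cannot have one strict sign on the whole circle. So (4.2) gives $|\theta|\le C\ell$, and therefore $d=1+O(\ell^2)$. Since $\ell$ decays exponentially, $1-d$ is integrable. Then (2.5) shows that $\mathcal E$ is comparable to $e^{-c\tau}$, and by Proposition 2.1 so is $\ell$. Moreover $\mathrm{Var}\{\mu\}\le\mathcal E$ by (2.1). Thus (4.2) gives (1.7).

The last equation of (2.5) now reads
$$R'=-(2-c)\big(R-\tfrac23\big)+O(e^{-2c\tau}),$$
so $R=\frac23+O(e^{-\omega\tau})$. The mean of $w$ with respect to $A\,dx$ is $d/R$. With (4.2), this gives
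$$w=\tfrac32+O(e^{-\omega\tau}).$$
By (2.1), $\mu_\tau=c+O(e^{-\omega\tau})$ and $\lambda_\tau=1+O(e^{-\omega\tau})$. Hence $\mu-c\tau$ and $\lambda-\tau$ converge uniformly, at the rate $e^{-\omega\tau}$. The first limit is a constant $\ln C_\infty$, because $\mathrm{Var}\{\mu\}\to0$. Finally $\rho=w/(4\pi t^2e^{2\mu})$, which completes (1.8). ∎

### 4.2. Proof of Theorem 2

Suppose that the solution of Theorem 1 satisfies (2.4) with equality. Let $\langle\cdot\rangle$ and $\mathrm{Cov}$ denote mean and covariance with respect to $A\,dx/\ell$. Put
$$V_\varphi=\mathrm{Cov}(\varphi,\varphi),\qquad V_\theta=\langle\theta^2\rangle,\qquad V=V_\varphi+V_\theta,$$
$$H=-\ln q=\nu\ln\langle E\rangle-\ln\langle w^\nu\cosh\theta\rangle .$$
The states of the solution lie in a compact set. We have $E^\nu\ge w^\nu(1+2\sinh^2\theta)^{1/2}$, and $E\mapsto E^\nu$ is strictly concave. So $H$ is comparable to $V$. From (2.4) and (2.5),
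$$H'=\nu c(1-d)-(1-\nu)(1-K)\,\frac{\mathrm{Cov}(w,\,w^\nu\cosh\theta)}{\langle w^\nu\cosh\theta\rangle}. \tag{4.3}$$
Thus $|H'|\le CH$. The data are not homogeneous, so $H(0)>0$, and hence $H>0$ for all time.

As $\tau\to\infty$, we have $w\to3/2$ and $\theta\to0$ uniformly. Expanding to second order, and using $\nu(1-\nu)=k^2/4$, we get
$$H=\tfrac12V+o(V),\qquad H'=cV_\theta-(2-c)V_\varphi+o(V). \tag{4.4}$$

To compare $V_\varphi$ with $V_\theta$, let $G=\mathrm{Cov}(E,\mu)$. The oscillation of $\mu$ is at most $\ell\langle|J|\rangle\le C\ell V^{1/2}$, so $G=O(\ell V)$. By (2.2),
$$\big(A(E-\langle E\rangle)\big)_\tau+J_x=-\big(c+(1-K)\langle E\rangle\big)A\,(w-\langle w\rangle).$$
Test this equation with the Lipschitz function $\mu$, and use (2.1). The result is
$$G'=\mathrm{Cov}(E,P)-\langle J^2\rangle+O(\ell V)=\tfrac94\gamma^2(V_\varphi-V_\theta)+o(V).$$
Combining this with (4.4), we see that $\tilde H=H+4G/(9\gamma^2)$ satisfies
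$$\tilde H=\tfrac12V+o(V),\qquad \tilde H'=(2c-2+o(1))\tilde H .$$
So $V\ge e^{(2c-2-o(1))\tau}$. But (1.7) gives $V\le Ce^{-2c\tau}$. This is a contradiction, since $c>1/2$, and the first assertion follows.

For the second we use weak–strong uniqueness [7, Chapter 5]. Consider a system of balance laws with smooth flux and source, and with an entropy whose Hessian is positive definite on a convex state space. A Lipschitz solution then coincides with every $L^1$-continuous weak solution that has the same data, takes values in a compact set, and satisfies the entropy inequality.

System (2.2), in the variables $(AE,AJ,A)$ with $A>0$ and $E>|J|$, has the entropy $A^2-Aw^\nu\cosh\theta$. Its entropy inequality follows from (2.4) and the equation for $A$. Its Hessian is positive definite. Indeed, the Hessian of $-w^\nu\cosh\theta$ in $(E,J)$, written in terms of $L=\ln w$ and $\theta$, is the positive form
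$$\nu w^\nu\big[(1-\nu)\cosh\theta\,dL^2+2K\sinh\theta\,dL\,d\theta+\gamma\cosh\theta\,d\theta^2\big],$$
and the term $A^2$ supplies the remaining direction.

A global, locally Lipschitz solution would therefore coincide with the solution of Theorem 1. It would also satisfy (2.4) with equality, which we have shown to be impossible. ∎

## 5. Interaction Estimates

We prove Proposition 2.3. The jump in $U$ across a wave depends only on its family and strength. So waves of different families cross unchanged.

By reflection, it remains to consider two incoming 2-waves $\beta_1,\beta_2$, whose order does not matter. By (2.12), the outgoing strengths satisfy
$$\beta'=\beta_1+\beta_2+\alpha',\qquad h(\alpha')+h(\beta')=h(\beta_1)+h(\beta_2). \tag{5.1}$$
After $\beta'$ is eliminated, the left side of the second equation is increasing in $\alpha'$. Let $[\Phi]$ denote the change in $\Phi$.

**(1) Two rarefactions.** Here $\alpha'=0$ and nothing changes.

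**(2) Two shocks.** By convexity, $h(\beta_1+\beta_2)\ge h(\beta_1)+h(\beta_2)$. So $\alpha'\le0$ and $0<\beta'=\beta_1+\beta_2-|\alpha'|$. Thus
$$[\Phi]=|\alpha'|-(1+\varepsilon)|\alpha'|=-\varepsilon|\alpha'| .$$

**(3) A shock $\beta_1>0$ and a rarefaction $\beta_2=-m<0$.** Since $h'\ge1$, we have $h(\beta_1-m)\le h(\beta_1)-m$. So $\alpha'\ge0$. There are two possible outcomes.

- *Suppose $\beta'\ge0$.* Then $h(\beta_1)-h(\beta')=m+h(\alpha')>0$, so $\beta'<\beta_1$. Since $\beta_1-\beta'=m-\alpha'$ and $h'\le1/k$, we get $m+\alpha'\le(m-\alpha')/k$. That is, $\alpha'\le(1-\varepsilon)m$. The rarefaction loses its whole strength $m\ge\alpha'$, and
$$[\Phi]=(1+\varepsilon)(2\alpha'-m)-m\le-\varepsilon m .$$

- *Suppose $\beta'<0$.* Then (5.1) gives $h(\alpha')+\alpha'=h(\beta_1)-\beta_1$, so $\alpha'<\beta_1$. The rarefaction loses $m-|\beta'|=\beta_1+\alpha'$, and
$$[\Phi]=(1+\varepsilon)(\alpha'-\beta_1)-(\beta_1+\alpha')\le-(\beta_1+\alpha').$$

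In every case the total strength of the 2-shocks does not increase, and $-[\Phi]$ has the two stated lower bounds. ∎

## References

1. D. Amadori and A. Corli, *On a model of multiphase flow*, SIAM J. Math. Anal. 40 (2008).
2. D. Amadori and G. Guerra, *Global BV solutions and relaxation limit for a system of conservation laws*, Proc. Roy. Soc. Edinburgh A 131 (2001).
3. F. Asakura, *Decay of solutions for the equations of isothermal gas dynamics*, Japan J. Indust. Appl. Math. 10 (1993).
4. A. P. Barnes, P. G. LeFloch, B. G. Schmidt and J. M. Stewart, *The Glimm scheme for perfect fluids on plane-symmetric Gowdy spacetimes*, Class. Quantum Grav. 21 (2004).
5. J.-M. Bony, *Solutions globales bornées pour les modèles discrets de l'équation de Boltzmann, en dimension 1 d'espace*, Journées Équations aux dérivées partielles (1987).
6. A. Bressan, *Hyperbolic Systems of Conservation Laws*, Oxford University Press, 2000.
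7. C. M. Dafermos, *Hyperbolic Conservation Laws in Continuum Physics*, 4th ed., Springer, 2016.
8. D. Fajman, M. Maliborski, M. Ofner, T. Oliynyk and Z. Wyatt, *Phase transition between shock formation and stability in cosmological fluids*, preprint (2024).
9. J. Glimm, *Solutions in the large for nonlinear hyperbolic systems of equations*, Comm. Pure Appl. Math. 18 (1965).
10. J. Glimm and P. D. Lax, *Decay of solutions of systems of nonlinear hyperbolic conservation laws*, Mem. Amer. Math. Soc. 101 (1970).
11. J. Groah and B. Temple, *Shock-wave solutions of the Einstein equations with perfect fluid sources: existence and consistency by a locally inertial Glimm scheme*, Mem. Amer. Math. Soc. 172 (2004).
12. N. Grubic and P. G. LeFloch, *Weakly regular Einstein–Euler spacetimes with Gowdy symmetry. The global areal foliation*, arXiv:1212.1301.
13. P. D. Lax, *Development of singularities of solutions of nonlinear hyperbolic partial differential equations*, J. Math. Phys. 5 (1964).
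14. B. Le Floch and P. G. LeFloch, *Stability and instability of torus-symmetric Einstein spacetimes with square-integrable connection*, arXiv:2605.31585; *Finite-energy spacetimes with torus symmetry. Cauchy stability of Einstein–Euler and Einstein–Navier–Stokes areal flows*, arXiv:2608.31171.
15. P. G. LeFloch and A. D. Rendall, *A global foliation of Einstein–Euler spacetimes with Gowdy-symmetry on $T^3$*, Arch. Ration. Mech. Anal. 201 (2011).
16. E. Marshall, *Instability of slowly expanding FLRW spacetimes*, preprint (2025).
17. T. Nishida, *Global solution for an initial boundary value problem of a quasilinear hyperbolic system*, Proc. Japan Acad. 44 (1968).
18. M. Ofner and T. Oliynyk, *Sharp lifespan results for plane-symmetric fluids on decelerated spacetimes*, arXiv:2609.38118.
19. G. Rein, *Cosmological solutions of the Vlasov–Einstein system with spherical, plane, and hyperbolic symmetry*, Math. Proc. Cambridge Philos. Soc. 119 (1996).
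20. A. D. Rendall and F. Ståhl, *Shock waves in plane symmetric spacetimes*, Comm. Partial Differential Equations 33 (2008).
21. I. Rodnianski and J. Speck, *The nonlinear future stability of the FLRW family of solutions to the irrotational Euler–Einstein system with a positive cosmological constant*, J. Eur. Math. Soc. 15 (2013).
22. J. Smoller and B. Temple, *Global solutions of the relativistic Euler equations*, Comm. Math. Phys. 156 (1993).
23. J. Speck, *The stabilizing effect of spacetime expansion on relativistic fluids with sharp results for the radiation equation of state*, Arch. Ration. Mech. Anal. 210 (2013).
24. B. Temple and J. Smoller, *Expanding wave solutions of the Einstein equations that induce an anomalous acceleration into the Standard Model of Cosmology*, Proc. Natl. Acad. Sci. USA 106 (2009).
25. B. D. Wissman, *Global Solutions to the Ultra-Relativistic Euler Equations*, Ph.D. thesis, University of California, Davis, 2007, arXiv:0705.1333.
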